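\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,a4wide,tcolorbox,hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\acc}[1]{\overset{#1}{\rightsquigarrow}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}\par\smallskip}

\begin{document}

\title[Controllability of the Vlasov--Poisson system]{Approximate controllability of the Vlasov--Poisson system by localized electric fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

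\begin{abstract}
We study the Vlasov--Poisson system on the torus, controlled by an external electric field that vanishes outside a fixed open set $\omega$. Such a control can only rearrange the distribution function, and it acts only on the particles inside $\omega$.

We prove that if any positive amount of mass ever enters $\omega$, then every rearrangement of the initial state can be reached, up to an arbitrarily small error in $L^1$. The data may be large. The set $\omega$ is arbitrary in dimensions one and two; in dimension three it has to meet every long segment. The proof corrects the particles individually when they cross $\omega$. To make them all cross, we turn a part of the plasma into fast beams whose field pushes the rest in a fixed direction.

If only the charges that generate the external field are confined to $\omega$, the conclusion holds in dimensions two and three for every $\omega$, every initial state and every control time.
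\end{abstract}

\maketitle

\section{Introduction}

Steering a plasma by external fields is a basic task in fusion research and in the physics of particle beams. Its kinetic formulation has lately received much attention, mostly with the aim of confining the plasma or suppressing its instabilities, see e.g. \cite{ADFP,ELWY,XLM,YH}.

The simplest kinetic model of a plasma is the Vlasov--Poisson system
\begin{equation}\label{eq:VP}
\partial_tf+v\cdot\nabla_xf+E[\rho_f]\cdot\nabla_vf=0,\qquad \rho_f=\int f\,dv,\qquad E[\rho]=-\nabla G*\rho .
\end{equation}
The unknown $f(t,x,v)\ge0$ is the density of particles with position $x\in\T^d=\R^d/\Z^d$ and velocity $v\in\R^d$, where $d\le3$. The Green function $G$ solves $-\Delta G=\delta_0-1$. Thus \eqref{eq:VP} is a continuity equation in phase space whose vector field is nonlocal, with a singular kernel.

An external electric potential $U(t,x)$ changes the equation into
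\begin{equation}\label{eq:VPU}
\partial_tf+v\cdot\nabla_xf+\big(E[\rho_f]-\nabla_x U\big)\cdot\nabla_vf=0 .
\end{equation}
An actuator occupies only a part of the domain. This leads to the question that we address.

\begin{tcolorbox}
Which states can be reached from a given state $f_0$, if the external field has to vanish outside a small fixed region?
\end{tcolorbox}

We first specify the controls. Given a nonempty open set $\omega\subset\T^d$, we call $U$ \emph{admissible} if
\begin{equation}\label{eq:adm}
U\in C_c^\infty\big((0,T)\times\omega\big).
\end{equation}
These controls have three limitations.
\begin{enumerate}[(a)]
\item The flow of \eqref{eq:VPU} preserves the Lebesgue measure. Hence $f(t)$ is a \emph{rearrangement} of $f_0$: the sets $\{f(t)>\lambda\}$ and $\{f_0>\lambda\}$ have the same measure for all $\lambda>0$.
\item Particles with the same position receive the same force, whatever their velocities.
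\item Outside $\omega$, a particle feels only the field of the plasma. The $L^1$ norm of this field is bounded in terms of the total mass, however large the control is.
\end{enumerate}
We shall see in Section~\ref{s:sharp} that one can expect neither exact controllability nor controllability in short time. We therefore use the following notion.

\begin{definition}
A function $f_1$ is \emph{approximately reachable} from $f_0$ if, for every $\eps>0$, there are $T>0$ and an admissible control such that \eqref{eq:VPU} has a classical solution on $[0,T]$ with $f(0)=f_0$ and $\|f(T)-f_1\|_{L^1}<\eps$.
\end{definition}

\begin{remark}
The closest earlier results concern three related problems.
\begin{enumerate}[1.]
\item \emph{Control by a source.} Glass \cite{Glass} added to \eqref{eq:VP} a source term supported in $\omega$. He proved exact controllability for small data when $d=2$, and for large data when $\omega$ contains a hyperplane; see also \cite{GHK}. A source creates and removes particles with any velocity and in any amount, so that (a)--(c) do not apply.
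\item \emph{Fields acting everywhere.} If $\omega=\T^d$, the control can cancel $E[\rho_f]$, a strategy used for instance in \cite{XLM}. What remains is the linear Liouville equation. Its approximate controllability by nonlocalized potentials was studied by Kazandjian, Pozzoli and Sigalotti \cite{KPS}.
\item \emph{First order models.} When the control is a localized velocity, Duprez, Morancey and Rossi \cite{DMR} proved approximate controllability in the absence of interaction. Pogodaev and Rossi \cite{PR} studied stabilization near a trajectory for Lipschitz interactions. Both papers assume that the uncontrolled flow carries every particle through $\omega$.
\end{enumerate}
To our knowledge, no controllability theorem was available for \eqref{eq:VPU} with a localized field, even for $d=1$ or for small data.
\end{remark}

Our proof has a point in common with the method of \cite{PR}. There one first decides what should happen to each labelled particle while it crosses $\omega$. One then shows that the position of a particle determines its label, so that this prescription is a genuine vector field. Our construction inside $\omega$ is similar, although no statement of \cite{PR} is used.

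In our setting both ingredients have to be created. By (b), the position does not determine the label. We repair this with an array of small lenses, which converts velocities into positions. By (c), the control cannot itself bring the particles to $\omega$. For this we use the nonlocal coupling, which is the main obstacle in \cite{PR}: the particles that are already under control act on the others.

\subsection{Main result}
We make one assumption on the control set and one on the initial state.

\begin{tcolorbox}
\textbf{Assumption $(A_1)$:} Either $d\in\{1,2\}$ and $\omega$ is any nonempty open set, or $d=3$ and there is $L>0$ such that every closed segment of length $L$ meets the open set $\omega$.
\end{tcolorbox}

The requirement for $d=3$ is the geometric control condition of \cite{BLR}. It is satisfied by sets of arbitrarily small volume.

\begin{tcolorbox}
\textbf{Assumption $(A_2)$:} At some time $t_0\ge0$, the solution of \eqref{eq:VP} issuing from $f_0$ has positive mass in $\omega\times\R^d$.
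\end{tcolorbox}

Without $(A_2)$, the control has no effect at all. With it, (a) is the only obstruction.

\begin{theorem}\label{thm:main}
Let $f_0\in C_c^\infty(\T^d\times\R^d)$ be nonnegative, and let $(A_{1,2})$ hold. Then the states approximately reachable from $f_0$ are exactly the rearrangements of $f_0$.

If the target has compact support and positive mass in $\omega\times\R^d$, the control time is bounded independently of the accuracy $\eps$.
\end{theorem}

Since the solutions are uniformly bounded, the approximation holds in every $L^p$ with $p<\infty$. One possible target is the rearrangement of $f_0$ that is a nonincreasing function of $|v|$ alone, known as Gardner's ground state \cite{Gardner}. Another is $f_0(x,-v)$.

There is a second natural way to localize the actuator: one confines to $\omega$ the external charges, and lets their field extend to the whole torus. This class of controls contains \eqref{eq:adm}, up to a function of time added to $U$. For it, no assumption and no waiting time are needed.

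\begin{theorem}\label{thm:charge}
Let $d\in\{2,3\}$, let $\omega$ be any nonempty open set, and let $T,\eps>0$. Let $f_0\in C_c^\infty(\T^d\times\R^d)$ be nonnegative and let $f_1$ be a rearrangement of $f_0$. Then there is $\sigma\in C_c^\infty((0,T)\times\omega)$ with $\int\sigma\,dx=0$ such that \eqref{eq:VPU}, with $U=G*\sigma$, has a classical solution with $f(0)=f_0$ and $\|f(T)-f_1\|_{L^1}<\eps$.
\end{theorem}

We do not know whether Theorem~\ref{thm:main} holds for $d=3$ and arbitrary $\omega$. We also give no bound on the size of the control. In particular, the small fraction of particles that miss the target may carry a large energy.

Section~\ref{s:prelim} contains the notation and two stability estimates. Section~\ref{s:rearr} deals with rearrangements. In Section~\ref{s:proof} we prove both theorems and examine their sharpness.

\section{Characteristics and stability estimates}\label{s:prelim}

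In this section we recall the standard facts about \eqref{eq:VP}. We then compare a controlled solution with an uncontrolled one, and with a motion without interaction.

\subsection{Notation}
The initial state $f_0\ne0$ is fixed from now on.

\medskip
\begin{tabular}{ll}
$M$, $m$ & the maximum and the integral of $f_0$\\
$\D$ & the compactly supported rearrangements of $f_0$\\
$\D^\infty$ & the smooth elements of $\D$\\
$\|\cdot\|_p$ & the norm of $L^p$\\
$K$ & the kernel $-\nabla G$\\
$Z=(X,V)$ & the characteristic flow\\
$\varpi(r)$ & $r(1-\log r)$, an increasing concave function on $[0,1]$
\end{tabular}
\medskip

``Over $A$'' means ``in $A\times\R^d$''. We fix the additive constant in $G$ so that $G\ge0$. Rearrangements of $f_0$ are bounded by $M$ and are positive on sets of the same finite measure. Hence two of them are close in $L^1$ if and only if they are close in $L^2$.

\subsection{The field and the flow}
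The kernel $K$ is odd, and $|K(x)|\le C|x|^{1-d}$, $|\nabla K(x)|\le C|x|^{-d}$ for $x\neq0$. This gives the classical bounds
\begin{gather}
\|K*\rho\|_\infty\le C\|\rho\|_1^{1/d}\|\rho\|_\infty^{1-1/d},\label{eq:field}\\
\|K(\cdot-x)-K(\cdot-y)\|_1\le C\varpi(|x-y|).\label{eq:loglip}
\end{gather}
For $d=3$ and $0\le g\le M$ one also has, see \cite{Glassey},
\begin{equation}\label{eq:field3}
\|K*\rho_g\|_\infty\le C\|\rho_g\|_{5/3}^{5/9}\|\rho_g\|_\infty^{4/9},\qquad \|\rho_g\|_{5/3}\le C\Big(\int|v|^2g\Big)^{3/5}.
\end{equation}

\begin{proposition}\label{prop:basic}
\begin{enumerate}[\rm(1)]
\item For data in $\D^\infty$ and smooth $U$, equation \eqref{eq:VPU} has a unique local smooth solution. It can be continued as long as the velocities in its support stay bounded. If $U=0$, it is global.
\item For data in $\D$, equation \eqref{eq:VP} has a local solution with bounded support, transported by the measure preserving flow of its log-Lipschitz field. The same continuation criterion holds.
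\item If $f(t,x,v)$ solves \eqref{eq:VP}, so does $f(-t,x,-v)$.
\end{enumerate}
\end{proposition}

For the local theory see \cite{Glassey}; statement (2) follows by regularizing the data and using \eqref{eq:field}, \eqref{eq:loglip}. Global existence follows from \eqref{eq:field} for $d\le2$, see \cite{UO}. For $d=3$ it is the theorem of Batt and Rein \cite{BR}.

The next lemma is a variant of Loeper's estimate \cite{Loeper}. It requires no uniform bound on the velocities of the perturbed solution.

\begin{lemma}\label{lem:stab}
Let $f(t)\in\D$, $t\in[0,T]$, be a solution as in Proposition~\ref{prop:basic}(2). Let $f'(t)\in\D^\infty$ solve \eqref{eq:VP}. Then $\|f'(T)-f(T)\|_2\to0$ as $\delta:=\|f'(0)-f(0)\|_1\to0$.
\end{lemma}

\begin{proof}
Let $E,E'$ be the two fields, and let $P$ bound the velocities of $f$. Put
\[
D_t(z)=\min\Big\{1,\ \sup_{s\le t}\big(|X'_s-X_s|+|V'_s-V_s|\big)(z)\Big\},\qquad q(t)=\frac1m\int D_t\,f(0)\,dz .
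\]
Then
\[
m\dot q\le mq+\int_{\{D_t<1\}}\big(|E'-E|(X'_t)+|E(X'_t)-E(X_t)|\big)f(0)\,dz .
\]
The particles in this integral satisfy $|V'_t|\le P+1$. Their spatial density is therefore at most $CM(P+1)^d$, and the first term in the integral contributes at most $C\|E'-E\|_1$. By \eqref{eq:loglip},
\[
\|E'-E\|_1\le C\delta+C\int\varpi(D_t)f(0)\,dz,\qquad |E(X'_t)-E(X_t)|\le C\varpi(D_t).
\]
Jensen's inequality gives $\dot q\le C\delta+C\varpi(q)$, with $q(0)=0$. By Osgood's lemma, $q(T)\to0$ as $\delta\to0$. Hence $f'(T)\to f(T)$ weakly. The $L^2$ norms are equal, so the convergence is strong.
\end{proof}

\subsection{Kicks and flights}
A \emph{kick} is a map $(x,v)\mapsto(x,v-\nabla U(x))$ with $U\in C_c^\infty(\omega)$. A \emph{flight} of duration $\tau$ is the motion $(x,v)\mapsto(x+tv,v)$, $0\le t\le\tau$. A \emph{protocol} is a finite sequence of kicks and flights; its duration is the sum of the flight times. Such sequences are a usual tool in bilinear control, see e.g. \cite{KPS}.

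Given $\zeta\in C_c^\infty(\T^d\times\R^d)$, we denote by $\zeta_t$ its transport along a protocol and by $\zeta_{\rm end}$ the final function. We define the \emph{cost}
\[
\mathcal I=\int\Big(\sup_x\int|\nabla_v\zeta_t(x,v)|\,dv\Big)dt .
\]

\begin{lemma}\label{lem:protocol}
Consider a protocol of duration $\tau$, a function $\zeta$ as above, $f\in\D^\infty$ and $\eps>0$. Some admissible control steers $f$, in time at most $\tau+\eps$, to a state $f_{\rm end}\in\D^\infty$ such that
\[
\|f_{\rm end}-\zeta_{\rm end}\|_2^2\le\|f-\zeta\|_2^2+2Mm\|K\|_1\,\mathcal I+\eps .
\]
\end{lemma}

\begin{proof}
During a flight we apply no control. The norms $\|f(t)\|_2$ and $\|\zeta_t\|_2$ are constant, and
\begin{equation}\label{eq:test}
\Big|\frac d{dt}\int f\zeta_t\Big|=\Big|\int f\,E[\rho_f]\cdot\nabla_v\zeta_t\Big|\le Mm\|K\|_1\sup_x\int|\nabla_v\zeta_t|\,dv .
\end{equation}
We realize a kick by the pulse $\lambda^{-1}\vartheta(t/\lambda)U(x)$, where $0\le\vartheta\in C_c^\infty(0,1)$ and $\int\vartheta=1$. By \eqref{eq:field}, the velocities and the field of the plasma stay bounded on $[0,\lambda]$ as $\lambda\to0$. So the solution exists there for small $\lambda$, and its flow converges to the kick uniformly on compact sets. A kick is an isometry of $L^2$. It remains to choose the lengths of the pulses, one after another, small enough.
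\end{proof}

\begin{remark}\label{rem:kick}
The proof also works for kicks with $U=G*\sigma$, and then produces controls of the kind in Theorem~\ref{thm:charge}. Moreover, a kick matters only on the spatial projection of the support of the current function $\zeta_t$. Approximating $\nabla U$ uniformly on that set adds an arbitrarily small error in $L^2$.
\end{remark}

\section{Rearrangements}\label{s:rearr}

In this section we reduce rearrangements to permutations of cubes, in the spirit of \cite{Lax}, and introduce a convenient way to concatenate controls.

Fix $R>0$ and a power of two $N$. Divide each of $\T^d$ and $(-R,R)^d$ into $N^d$ equal cubes. The product of a spatial cube and a velocity cube is called a \emph{cell}. A permutation of cells acts on each of them by a translation, and is the identity elsewhere.

\begin{lemma}\label{lem:perm}
Let $O\subset\T^d$ be open, and let $O_N$ be the union of the closed spatial cubes contained in $O$. Let $f,g\ge0$ be bounded, vanish outside $O\times(-R,R)^d$, and be rearrangements of each other. Let $\bar f$ be the average of $f$ on each cell over $O_N$, and zero elsewhere. Then $\bar f\to f$ in $L^2$ as $N\to\infty$, and there are permutations $\pi$ of the cells over $O_N$ such that $\bar f\circ\pi^{-1}\to g$ and $f\circ\pi^{-1}\to g$ in $L^2$.
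\end{lemma}

\begin{proof}
The sets $O_N$ increase to $O$, so $\bar f\to f$, and likewise $\bar g\to g$. Choose $\pi$ so that the values of $\bar f\circ\pi^{-1}$ are ordered as those of $\bar g$. The decreasing rearrangement $u\mapsto u^*$ does not increase $L^2$ distances \cite[Theorem 3.5]{LL}, and $f^*=g^*$. Thus
\[
\|\bar f\circ\pi^{-1}-\bar g\|_2=\|\bar f^*-\bar g^*\|_2\le\|\bar f-f\|_2+\|g-\bar g\|_2 .\qedhere
\]
\end{proof}

\begin{definition}
For $f,g\in\D$ and $T\ge0$, we write $f\acc{T}g$ if the following holds. For every $\eps>0$ there is $\delta>0$ such that any $f'\in\D^\infty$ with $\|f'-f\|_2<\delta$ can be steered by an admissible control, in time at most $T+\eps$, to some $g'\in\D^\infty$ with $\|g'-g\|_2<\eps$.
\end{definition}

This relation is transitive, with addition of the times, and it is closed under limits in $g$. By Lemma~\ref{lem:stab}, $f(0)\acc{T}f(T)$ for every uncontrolled solution with bounded support.

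\begin{lemma}\label{lem:target}
Every rearrangement $f_1$ of $f_0$ is a limit in $L^1$ of elements of $\D$ with positive mass over $\omega$.
\end{lemma}

\begin{proof}
Remove from $f_1$ its part in $\{|v|>R\}$, with $R$ large, and a further piece of small positive mass. Put a rearrangement of what was removed in a bounded subset of $\omega\times\{|v|>R\}$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

In Section~\ref{s:local} we show that the particles over $\omega$ can be rearranged at will, in negligible time. In Section~\ref{s:beams} we choose the beams, and in Section~\ref{s:capture} we prove that they drive the whole plasma into $\omega$ in finite time. Theorem~\ref{thm:main} then follows by time reversal in Section~\ref{s:end}. Section~\ref{s:charge} contains the proof of Theorem~\ref{thm:charge}.

\subsection{Admissible control: rearranging the particles over $\omega$}\label{s:local}

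We call $g\in\D$ a \emph{local rearrangement} of $f\in\D$ if $f=g$ outside $\omega\times\R^d$.

\begin{proposition}\label{prop:local}
If $g$ is a local rearrangement of $f$, then $f\acc{0}g$.
\end{proposition}

\begin{proof}
Fix $\eps>0$. By Lemma~\ref{lem:protocol}, it suffices to find $\zeta$ and a protocol, of arbitrarily small duration and cost, such that $\|\zeta-f\|_2\le3\eps$ and $\|\zeta_{\rm end}-g\|_2\le4\eps$.

\step{Step 1: Choose $\zeta$.}
Take $R$ such that the velocities of $f$ and $g$ lie in $(-R,R)^d$. Apply Lemma~\ref{lem:perm} to $f1_\omega$ and $g1_\omega$, with $O=\omega$. Fix $N$ and $\pi$ such that
\[
\|\bar f-f1_\omega\|_2<\eps,\qquad\|\bar f\circ\pi^{-1}-g1_\omega\|_2<\eps,
\]
and put $\Omega=O_N$. Choose a smooth function $\zeta^{\rm out}$, with compact support over $\T^d\setminus\Omega$, within distance $\eps$ of $f-f1_\omega=g-g1_\omega$.

Subdivide the spatial cubes of $\Omega$ into small open cubes $q$, with centres $x_q$ and side $2\ell$. The velocity cubes $J$, with centres $v_J$, are not subdivided. The permutation $\pi$ sends each small cell $q\times J$ to a small cell $q'\times J'$. On $q\times J$ we use the coordinates
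\[
x=x_q+\ell\xi,\qquad v=v_J+\frac RN\eta,\qquad \xi,\eta\in(-1,1)^d .
\]
Let $\chi\in C_c^\infty((-1,1)^d)$ be even. Define $\zeta^{\rm in}=\bar f\,\chi(\xi)\chi(\eta)$ on each small cell, and $\zeta=\zeta^{\rm in}+\zeta^{\rm out}$. We fix $\chi$ so close to $1$ in $L^2$ that $\|\zeta^{\rm in}-\bar f\|_2<\eps$. This norm does not depend on $\ell$.

\step{Step 2: Define the protocol.}
We prescribe each kick only for the particles in the support of the transported $\zeta^{\rm in}$. At the time of a kick, their positions will lie in compact subsets of disjoint open cubes in $\Omega$. On each cube the prescribed change of velocity will be the gradient of a polynomial. Hence it is produced by a potential supported in $\Omega$.

Let $\tau=\ell/R$. A \emph{turn} consists of the velocity change $-(x-x_q)/\tau$ on each $q$, a flight of duration $\tau$, and the same velocity change again. With $y=x-x_q$, it acts as
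\[
(y,v)\mapsto(y,\,v-y/\tau)\mapsto(\tau v,\,v-y/\tau)\mapsto(\tau v,\,-y/\tau).
\]
A particle with $v\in(-R,R)^d$ is back in its own cube $q$ at the second kick, so the formula is consistent. This is the pair of lenses that performs a Fourier transform in optics.

We begin with a turn. After it, the particles of $q\times J$ lie over $x_q+\tau J$. These cubes are pairwise disjoint: the position now determines the cell of origin.

Next comes a \emph{shift}. Let $w\in\R^d$ translate $x_q+\tau J$ onto $x_{q'}-\tau J'$. We add $w/\tau'$ to the velocity on the first cube, fly for a time $\tau'\ll\tau$, and subtract $w/\tau'$ on the second cube. The arrival cubes are pairwise disjoint too. For small $\tau'$, each particle arrives in a compact subset of the correct one.

We finish with another turn. In total, the point $(\xi,\eta)$ of $q\times J$ is sent to the point
\[
\big(-\xi,\ -\eta+N\tau'\tau^{-1}\xi\big)
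\]
of $q'\times J'$. Since $\chi$ is even, $\zeta^{\rm in}_{\rm end}\to\zeta^{\rm in}\circ\pi^{-1}$ as $\tau'\to0$. The duration is $2\tau+\tau'$. If it is small, $\zeta^{\rm out}$ never meets a kick and hardly moves. Therefore $\|\zeta_{\rm end}-g\|_2\le4\eps$ if $\ell$, and then $\tau'$, are small.

\step{Step 3: Estimate the cost.}
In the variables $(y/\ell,v/R)$, with time measured in units of $\tau$, a turn does not depend on $\ell$. So, during the two turns, $|\nabla_v\zeta^{\rm in}_t|$ and the velocities in the support are bounded independently of $\ell$ and $\tau'$. The turns cost at most $C\tau$.

During the shift, $\zeta_t^{\rm in}$ is a finite sum of terms $\psi(x-tv,v-w/\tau')$, where the functions $\psi\in C_c^\infty$ do not depend on $\tau'$. The shift costs at most $C_\ell\tau'$. Finally, $\zeta^{\rm out}$ costs at most $C\tau$. We conclude by choosing first $\ell$ and then $\tau'$.
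\end{proof}

\subsection{Choice of the beams}\label{s:beams}
A very fast bunch of particles that leaves $\omega$ and returns to it acts, on average, as a charged segment. We now choose finitely many parallel segments whose joint field has a positive component in one fixed direction at every point outside $\omega$.

Fix $r<1/8$ and a ball $B=B(x_0,r)$ with $B(x_0,3r)\subset\omega$. Let $\beta=1_B/|B|$. Fix a unit vector $e$ with rationally independent coordinates.

\begin{lemma}\label{lem:beams}
There are distinct numbers $s_1,\dots,s_n>0$, weights $a_i>0$ with sum $1$, and $c>0$, such that $B+s_ie\subset B(x_0,5r/2)$ in $\T^d$ and the potential
\[
W=G*\sum_ia_i\int_0^1\beta(\cdot-\theta s_ie)\,d\theta
\]
satisfies $-e\cdot\nabla W\ge c$ on $\T^d\setminus\omega$.
\end{lemma}

\begin{proof}
Let $u=G*\beta\in C^1(\T^d)$. For any $s_i>0$, put $a_i=s_i/\sum_js_j$. Then
\[
-e\cdot\nabla W(x)=\sum_i\frac{a_i}{s_i}\int_0^1\frac d{d\theta}u(x-\theta s_ie)\,d\theta=\frac1{\sum_js_j}\sum_i\big(u(x-s_ie)-u(x)\big).
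\]
If $x\notin\omega$, then $\Delta u=1-\beta=1$ on $B(x,r)$. Hence the mean of $u(x-y)-u(x)$ over the sphere $|y|=r$ equals $r^2/(2d)$. The half-line $\{se: s>0\}$ is dense in $\T^d$, and $u$ is uniformly continuous. So we can approximate this mean, uniformly in $x$, by an average over finitely many distinct points $y_i\equiv s_ie$ with $|y_i|<3r/2$.
\end{proof}

\subsection{Capture property}\label{s:capture}

\begin{proposition}\label{prop:capture}
Let $(A_1)$ hold, and let $f\in\D$ have mass $\mu_0>0$ over $\omega$. Then a finite sequence of local rearrangements and uncontrolled evolutions with bounded support transforms $f$ into a function that vanishes outside $\omega\times\R^d$.
\end{proposition}

The beams will give momentum to the remaining particles at a rate proportional to their mass, while giving them only a bounded amount of energy. This monotonicity argument is in the spirit of Morawetz's estimates \cite{Morawetz}. It is essential that no mass at all is left outside $\omega$: we shall run the construction backwards, and a small remainder could then be amplified.

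\begin{proof}
The construction depends on an even integer $T$, a speed $\bar P$, and a time step $h$ with $1/h\in\mathbb N$. They will be chosen in this order. The constants $C$, $C_i$ below do not depend on $T,\bar P,h$. The symbols $O$ and $o$ refer to $h\to0$ with $T,\bar P$ fixed, and are uniform in all other variables.

\step{Step 1: Define the sequence.}
Let $t_j=jh$, and let $\mu_j$ be the mass over $\omega$ at time $t_j$. Cut the part of the state lying over $\omega$ into $n$ pieces, carried by disjoint sets, with masses $a_i\mu_j$. Replace the $i$-th piece by its rearrangement of the form
\[
1_B(x)\,g_i\big(v-s_ie/h\big),
\]
with $g_i$ radial and nonincreasing. We call it the $i$-th \emph{beam}. Its spatial density is $a_i\mu_j\beta$. The support of $g_i$ lies in a ball whose radius $R_0$ depends only on $|B|$ and $|\{f_0>0\}|$. For small $h$ the beams are disjoint, so we have performed a local rearrangement. We then let the system evolve without control until $t_{j+1}$.

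For a label $z$ in the support of $f$, let $t_*(z)\le\infty$ be the first time $t_j$ at which the particle is in $\omega$. The particle is \emph{free} for $t<t_*(z)$. We write $m_F$, $\rho_F$, $E_F$ for the mass, the density and the field of the free particles, and $E_B$ for the field of the beams.

We argue by induction on $j<T/h$, assuming that the free speeds are at most $\bar P-1$ up to time $t_j$. Just after the rearrangement, all velocities lie in one ball of radius $\bar P-1$ and $n$ balls of radius $R_0$. As long as these radii have grown by at most $1$, the field is bounded in terms of $\bar P$, by \eqref{eq:field}. So, for small $h$, the solution exists on $[t_j,t_{j+1}]$ and every velocity changes by $O(h)$. In particular, the spatial density of the beams and $|E_B|$ are at most $C$.

A particle of the $i$-th beam satisfies
\begin{equation}\label{eq:flight}
|X(t_j+\theta h)-X(t_j)-\theta s_ie|\le(R_0+1)h,\qquad\theta\in[0,1].
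\end{equation}
It is therefore back in $\omega$ at time $t_{j+1}$, and the sequence $\mu_j$ is nondecreasing. The estimates of Steps 2--4 hold up to time $t_{j+1}$. They will close the induction in Step 5.

\step{Step 2: Compute the action of the beams on a free particle.}
We claim that
\begin{equation}\label{eq:EB}
E_B(t_j+\theta h,x)=\mu_j\sum_ia_i(K*\beta)(x-\theta s_ie)+o(1).
\end{equation}
Indeed, we are comparing the fields of two bounded densities whose particles are at distance at most $Ch$, by \eqref{eq:flight}. The particles within distance $\sqrt h$ of $x$ contribute $O(\sqrt h)$ to either field. The others contribute $O(h|\log h|)$ to the difference, by the bound on $\nabla K$.

The main term in \eqref{eq:EB} is uniformly continuous in $x$, and its mean in $\theta$ is $-\mu_j\nabla W(x)$. The position and the velocity of a free particle change by $O(h)$ in one step. Along its trajectory we thus have
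\begin{align*}
\int_{t_j}^{t_{j+1}}E_B\,dt&=-h\mu_j\nabla W(X(t_j))+o(h),\\
\int_{t_j}^{t_{j+1}}E_B\cdot V\,dt&=-\mu_j\big[W(X(t_{j+1}))-W(X(t_j))\big]+o(h).
\end{align*}
Since $X(t_j)\notin\omega$, the first formula and Lemma~\ref{lem:beams} give, for small $h$,
\begin{equation}\label{eq:push}
\int_{t_j}^{t_{j+1}}e\cdot E_B\,dt\ge\gamma h,\qquad\gamma:=c\mu_0/2 .
\end{equation}
We sum the second formula by parts, using that $\mu_j$ is monotone and at most $m$. An incomplete step contributes $O(h)$. For small $h$ we obtain
\begin{equation}\label{eq:work}
\Big|\int_0^tE_B\cdot V\,ds\Big|\le3m\|W\|_\infty+1,\qquad t\le t_*(z).
\end{equation}

\step{Step 3: Show that $m_F(t)\le C(1+t)^{-2}$.}
Let $\mathcal P=\frac12\iint G(x-y)\rho_F(x)\rho_F(y)\,dx\,dy$. Between the times $t_j$,
\[
\dot{\mathcal P}=-\int_{\{t_*>t\}}E_F\cdot V\,f\,dz .
\]
At the times $t_j$ some free particles are removed. Since $G\ge0$, this can only decrease $\mathcal P$, and $\mathcal P\ge0$. The total work of $E_F$ on the free particles is therefore at most $\mathcal P(0)$. Together with \eqref{eq:work}, this gives
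\begin{equation}\label{eq:energy}
\int|V(t\wedge t_*(z),z)|^2f(z)\,dz\le C ,
\end{equation}
where $\wedge$ denotes the minimum.

Since $K$ is odd, $\int E_F\rho_F\,dx=0$. So the interaction between free particles does not change their total momentum. For integer times $s<t$, we get from \eqref{eq:push}, \eqref{eq:energy} and the Cauchy--Schwarz inequality
\[
\gamma(t-s)\,m_F(t)\le\int_{\{t_*>s\}}e\cdot\big(V(t\wedge t_*)-V(s)\big)f\,dz\le C\sqrt{m_F(s)} .
\]
The numbers $b_k=4^km_F(2^k)$ thus satisfy $b_{k+1}\le C\sqrt{b_k}$, so they are bounded. The claim follows because $m_F$ is nonincreasing.

\step{Step 4: Bound the free velocities and the free field.}
Let $P(t)-1$ be the supremum of the free speeds on $[0,t]$, and let $F(t)-1$ be the supremum of $|E_F+E_B|$ on $[0,t]\times\T^d$. We prove that
\begin{equation}\label{eq:final}
P(t)\le C_1\log^4(2+t),\qquad\|E_F(t)\|_\infty\le C_1(1+t)^{-1/2}.
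\end{equation}
By \eqref{eq:field}, \eqref{eq:field3} and \eqref{eq:energy},
\begin{equation}\label{eq:FP}
F\le CP^{d-1}\quad\text{if }d\le2,\qquad F\le CP^{4/3}\quad\text{if }d=3 .
\end{equation}

If $d=1$ or $d=3$, every segment of some length $L$ meets $\omega$. By compactness, the same is true of a compact set $\omega_1\subset\omega$. If $d=2$, let $\omega_1=\overline B$. Choose $\delta\in(0,1]$ such that the closed $2\delta$-neighbourhood of $\omega_1$ lies in $\omega$, and assume $\bar Ph\le\delta$.

Consider a particle that is free at time $t$, with position $x$ and velocity $v$. Put $\tau=(\delta/F(t))^{1/2}$. Then
\begin{equation}\label{eq:miss}
\text{if }t\ge\tau,\text{ the segment }\{x-sv:0\le s\le\tau\}\text{ misses }\omega_1 .
\end{equation}
Indeed, the past trajectory stays within $F\tau^2=\delta$ of this segment. If the segment met $\omega_1$, the particle would have been in $\omega$ at one of the times $t_i\le t$.

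\emph{Case $d=1$ or $d=3$.} If $t\ge\tau$, then $|v|\tau<L$ by \eqref{eq:miss}. If $t<\tau$, then $|v|\le C+F\tau$. In both cases $|v|\le C\sqrt F$. By \eqref{eq:FP}, $P\le CP^{2/3}$, so $P\le C$. Then \eqref{eq:field} and Step 3 give $\|E_F\|_\infty\le C(1+t)^{-2/d}$, and \eqref{eq:final} follows.

\emph{Case $d=2$.} Here fast particles can avoid $\omega$, but only by moving close to finitely many rational directions, as in \cite{Glass}. Choose a real trigonometric polynomial
\[
p(x)=1+\sum_{k\in\Lambda}p_ke^{2\pi ik\cdot x},\qquad\Lambda\subset\Z^2\setminus\{0\}\text{ finite},
\]
that is negative outside $\omega_1$. For $t\ge1$, \eqref{eq:miss} gives
\[
0>\int_0^\tau p(x-sv)\,ds\ge\tau-\sum_{k\in\Lambda}\frac{|p_k|}{\pi|k\cdot v|}.
\]
Hence $\min_k|k\cdot v|\le C/\tau\le C\sqrt P$. The free velocities therefore lie in a set of area at most $CP^{3/2}$. By \eqref{eq:field} and Step 3,
\begin{equation}\label{eq:EF2}
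\|E_F(t)\|_\infty\le C\sqrt{m_F}\,P^{3/4}\le CP(t)^{3/4}/t,\qquad t\ge1 .
\end{equation}
On the other hand, \eqref{eq:work} gives $P^2\le C+CP\int_0^t\|E_F\|_\infty\,ds$, so that
\[
P(t)\le C+C\int_0^t\|E_F\|_\infty\,ds .
\]
For $t\le1$ we use $\|E_F\|_\infty\le CP$ and Gr\"onwall's lemma to get $P(1)\le C$. For $t\ge1$ we use \eqref{eq:EF2} to get $P^{1/4}\le C+C\log t$. Inserting this in \eqref{eq:EF2}, we obtain \eqref{eq:final}.

\step{Step 5: Show that no free particle is left at time $T$.}
Choose $T$ so large that
\[
C_1(1+T/2)^{-1/2}\le\gamma/2,\qquad 2C_1\log^4(2+T)<\gamma T/4 .
\]
Choose $\bar P$ so that $\bar P-1$ exceeds both $C_1\log^4(2+T)$ and the initial speeds. Finally, choose $h$ small enough for Steps 1--4. By \eqref{eq:final}, the induction of Step 1 continues up to time $T$.

Suppose that a particle is still free at time $T$. By \eqref{eq:push} and \eqref{eq:final}, its component $e\cdot V$ increases by at least $\gamma T/4$ during $[T/2,T]$. This is more than $2P(T)$, a contradiction. So every particle has been captured, and at time $T$ all the mass lies over $\omega$.
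\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{s:end}
A limit in $L^1$ of rearrangements of $f_0$ is a rearrangement of $f_0$. This proves one inclusion.

For the other, Lemma~\ref{lem:target} allows us to assume that $f_1\in\D$ has positive mass over $\omega$. Let $f_0$ evolve until the time given by $(A_2)$, and then apply Proposition~\ref{prop:capture}. By Lemma~\ref{lem:stab} and Proposition~\ref{prop:local}, we get $f_0\acc{T_0}g_0$ for some $T_0$ and some $g_0\in\D$ lying over $\omega$.

Write $\check f(x,v)=f(x,-v)$. Proposition~\ref{prop:capture} also gives a sequence of operations, of some duration $T_1$, leading from $\check f_1$ to a state $g_1$ lying over $\omega$. Reverse this sequence and change the sign of all velocities. By Proposition~\ref{prop:basic}(3), we obtain a sequence of the same kind, leading from $\check g_1$ to $f_1$. Finally, $\check g_1$ is a local rearrangement of $g_0$, because both lie over $\omega$. Hence
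\[
f_0\acc{T_0}g_0\acc{0}\check g_1\acc{T_1}f_1 .
\]
Since $f_0\in\D^\infty$, the state $f_1$ is approximately reachable, in time at most $T_0+T_1+1$. \qed

\subsection{Proof of Theorem~\ref{thm:charge}}\label{s:charge}
In this section, the relation $\rightsquigarrow$ refers to the larger class of controls $U=G*\sigma$. Proposition~\ref{prop:local} remains true. The beams are replaced by harmonic approximation, a tool also used in \cite{Glass}.

Take the grid of Section~\ref{s:rearr} so fine that $\omega$ contains two closed spatial cubes. Let $\Sigma$ be the union of all spatial cubes, closed and slightly shrunk. Since $d\ge2$, its complement is connected, and it contains a ball $B'\subset\omega$.

We claim that, if $U$ is affine near each cube of $\Sigma$, then $\nabla U$ is a uniform limit on $\Sigma$ of fields $\nabla G*\sigma$, with $\sigma\in C_c^\infty(B')$ of zero mean. Let $\nu$ be a vector measure on $\Sigma$ that annihilates these fields, and put $\psi=G*\operatorname{div}\nu$. Then $\psi$ is constant on $B'$ and $-\Delta\psi=\operatorname{div}\nu$. By analyticity, $\psi$ is constant outside $\Sigma$. After subtracting this constant, $\psi$ is supported in $\Sigma$, and
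\[
\int\nabla U\cdot d\nu=\langle\psi,\Delta U\rangle=0 .
\]
The claim follows from the Hahn--Banach theorem.

Let now $\Theta$ permute the spatial cubes $Q$ by translations $w_Q$, leaving the velocities unchanged. Then $f\acc{0}f\circ\Theta^{-1}$ for all $f\in\D$. To see this, approximate $f$ by a smooth $\zeta$ supported over the interior of a suitable $\Sigma$. Add $w_Q/\tau$ to the velocity on $Q$, fly for a time $\tau$, and subtract $w_Q/\tau$ on $Q+w_Q$. As for the shift in Section~\ref{s:local}, the cost is $O(\tau)$ and $\zeta_{\rm end}\to\zeta\circ\Theta^{-1}$ as $\tau\to0$. The claim and Remark~\ref{rem:kick} allow us to apply Lemma~\ref{lem:protocol}.

Every transposition of two cells is conjugate, by such a map $\Theta$, to a transposition of two cells over $\omega$. By Proposition~\ref{prop:local}, $f\acc{0}f\circ\pi^{-1}$ for every permutation $\pi$ of the cells. By Lemma~\ref{lem:perm} with $O=\T^d$, we conclude that $f\acc{0}g$ for all $f,g\in\D$.

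It remains to arrive at the given time $T$. By Lemma~\ref{lem:target}, we may assume $f_1\in\D$. Apply \eqref{eq:test} with $\zeta$ close to $f_1$. It gives $\delta\in(0,T)$ such that any uncontrolled solution in $\D^\infty$ starting $\delta$-close to $f_1$ stays $\eps$-close to it for a time $\delta$. We let $f_0$ evolve without control until $T-\delta$, steer it $\delta$-close to $f_1$ in time less than $\delta$, and wait. \qed

\subsection{Sharpness of the result}\label{s:sharp}
Assumption $(A_2)$ cannot be weakened. If it fails, the uncontrolled solution vanishes over $\omega$ at all times, so it solves \eqref{eq:VPU} for every admissible $U$.

The time in Theorem~\ref{thm:main} cannot be arbitrarily short. Let $\zeta$ be supported over $\T^d\setminus\overline\omega$, with $\int f_0\zeta>0$. For small $t$, the function $\zeta(x-tv,v)$ still vanishes over $\omega$, so \eqref{eq:test} holds whatever the control is. Hence, for a while, $f(t)$ keeps a fixed distance from all states that lie over $\omega$.

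Our last example shows that the $L^1$ norm cannot be replaced by the uniform norm, even for smooth targets and $\omega=\T^d$. In particular, exact controllability fails.

\begin{example}
Let $d=1$. Let $\varphi$ be smooth and even, strictly decreasing on $[0,2]$, and zero on $[2,\infty)$. Put
\[
f_0(x,v)=\varphi(v),\qquad f_1(x,v)=\varphi\big(v-\tfrac15\sin2\pi(x+v)\big).
\]
The function $f_1$ is obtained from $f_0$ by two shears, so it is a rearrangement of $f_0$. Its level set $\{f_1=\varphi(1)\}$ consists of the two curves
\[
y\mapsto\big(y-\tfrac15\sin2\pi y,\ \pm1+\tfrac15\sin2\pi y\big).
\]
Since $2\pi/5>1$, each curve has an S-shaped fold near $y=0$: it comes from the left on a lower branch, turns back, and leaves to the right on an upper branch.

Suppose that $\|f(T)-f_1\|_\infty$ is small for some controlled solution. The image $\Gamma$ of the circle $\{v=1\}$ under the flow is connected, so it lies in a thin neighbourhood of one of the two curves. Let $\phi=G*\rho_f+U$ be the total potential, and define
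\[
S(x)=\min\Big\{y(0)+\int_0^T\Big(\tfrac12\dot y^2-\phi(t,y)\Big)dt\ :\ y(T)=x\Big\},\qquad x\in\R .
\]
The minimizers are characteristics with initial velocity $1$. Hence $(x,S'(x))\in\Gamma$ wherever $S'$ exists. The function $S$ is semiconcave, so $S'$ has no upward jumps. But a graph that stays close to an S-shaped curve must jump upwards to pass from the lower branch to the upper one. This contradiction shows that $\|f(T)-f_1\|_\infty$ is bounded below by a positive constant, independently of $T$ and $U$.
\end{example}

\end{document}
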